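\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\reg}{\mathfrak{r}_M}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Stable minimal hypersurfaces without area bounds]{Curvature estimates for stable minimal hypersurfaces without area bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in arbitrarily high dimension, that a two-sided stable minimal immersion whose second fundamental form is small in the scale-invariant $L^2$ sense satisfies a pointwise curvature estimate. No area bound, embeddedness or properness is assumed. More generally, the area of the set where the regularity scale is small is controlled linearly by the integral of the squared curvature. We deduce a Bernstein theorem with optimal growth exponent, and a partial regularity theorem for closed minimal hypersurfaces of arbitrary volume with a lower bound on one Jacobi eigenvalue.
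\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a two-sided minimal hypersurface immersed in $\R^{n+1}$, with unit normal $\nu$ and second fundamental form $A$. We write $\B_R(x)$ for intrinsic balls and $B_R$ for Euclidean ones. Recall that $M$ is \textsl{stable} if $\int|A|^2v^2\le\int|\nabla v|^2$ for every compactly supported Lipschitz function $v$. The regularity theory of these objects began, in higher dimension, with an inequality of Schoen, Simon and Yau.

\begin{theorem}\cite{SSY75}\label{thm:ssy}
If $M$ is stable and $4\le q<4+\sqrt{8/n}$, then
\[
\int_M|A|^qv^q\le C(n,q)\int_M|\nabla v|^q
\]
for every compactly supported Lipschitz function $v\ge0$.
\end{theorem}

This estimate requires nothing of the area of $M$, but the passage to pointwise information does. The curvature bounds in \cite{SSY75}, the compactness theorem of Schoen and Simon \cite{SS81}, and their extensions to immersions \cite{Bel25,MX26} all concern hypersurfaces of bounded area. For $n\le6$ that hypothesis is now known to be superfluous. By \cite{Sch83} and the solution of the stable Bernstein problem \cite{CL24,CLMS24,Maz24,HLW26}, one has $|A(x)|\le C/R$ whenever $\B_R(x)$ is relatively compact.

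For $n\ge7$ such an estimate is false, as the smooth hypersurfaces asymptotic to the Simons cone show \cite{BDG69}. One can only hope for $\varepsilon$-regularity theorems, and for bounds on the size of the region of large curvature. The closest results to ours are due to Bellettini.

\begin{theorem}\cite{Bel25}\label{thm:bel}
Let $M$ be stable and properly immersed in $B_2$.
\begin{enumerate}
\item If $n\le6$, $\Hn(M)\le\Lambda$ and $\int_M|A|^2\le\varepsilon(n,\Lambda)$, then $|A|$ is uniformly bounded in a smaller ball.
\item For any $n$, if $\int_M(1-\langle\nu,e\rangle^2)\le\varepsilon(n)$ for a unit vector $e$, then in a smaller ball $M$ is a union of smooth graphs.
\end{enumerate}
\end{theorem}

In the second statement all sheets must be close to one direction, and in applications the hypothesis is checked by means of an area bound. For instance, Colding and Minicozzi \cite{CM26} first derive such a bound from a height bound. Smallness of $\int|A|^2$ singles out no direction: a priori $M$ could consist of arbitrarily many almost flat sheets, in arbitrary positions, joined along tiny regions.

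Here we show that the first statement needs neither the restriction on the dimension nor the area bound. Define the \textsl{regularity scale}
\[
\reg(x):=\sup\{s>0:\ \B_s(x)\text{ is relatively compact and }|A|\le1/s\text{ on }\B_s(x)\}.
\]
This function is $1$-Lipschitz, and near $x$ the hypersurface is a graph over a disc of radius comparable to $\reg(x)$. For $E\subset M$ let $E_s$ be the intrinsic $s$-neighbourhood of $E$. In view of the pointwise estimates recalled above, we assume $n\ge6$ throughout.

\begin{theorem}\label{thm:main}
Let $M^n$ be a two-sided stable minimal hypersurface immersed in $\R^{n+1}$, not necessarily complete or proper.
\begin{enumerate}
\item There are $c,C>0$, depending only on $n$, with the following property. If $s>0$ and $E\subset M$ is a Borel set such that $\B_{5s}(x)$ is relatively compact for all $x\in E$, then
\[
\Hn\big(\{x\in E:\reg(x)<cs\}\big)\le Cs^2\int_{E_{4s}\cap\{|A|>c/s\}}|A|^2 .
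\]
\item For every $q\ge2$ there are $\varepsilon,C>0$, depending only on $n$ and $q$, such that if $\B_R(x)$ is relatively compact and $R^{q-n}\int_{\B_R(x)}|A|^q\le\varepsilon$, then
\[
\sup_{\B_{R/2}(x)}|A|^q\le CR^{-n}\int_{\B_R(x)}|A|^q .
\]
\end{enumerate}
\end{theorem}

To the best of our knowledge, neither assertion was known for any $n\ge7$. Letting $R\to\infty$ in the second one gives a Bernstein theorem.

\begin{corollary}\label{cor:bern}
Let $M^n\to\R^{n+1}$ be a complete, connected, two-sided stable minimal immersion and let $q\ge2$. If
\[
\liminf_{R\to\infty}R^{q-n}\int_{\B_R(x)}|A|^q<\varepsilon(n,q)
\]
for some $x\in M$, then $M$ is a hyperplane. In particular, this is the case if $|A|\in L^q(M)$ for some $2\le q<n$.
\end{corollary}

For $q=2$, do Carmo and Peng \cite{dCP82} reached this conclusion under the assumption $\int_{\B_R}|A|^2=o(R^{2+2a})$ with $a<\sqrt{2/n}$. The exponent $n-2$ above is optimal, see Remark \ref{rem:sharp}. The case $|A|\in L^n$ is a theorem of Shen and Zhu \cite{SZ98}.

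The first part of Theorem \ref{thm:main} upgrades Theorem \ref{thm:ssy} from the curvature to the regularity scale.

\begin{corollary}\label{cor:Lq}
Let $M^n$ be a two-sided stable minimal hypersurface properly immersed in $B_2\subset\R^{n+1}$. For $4\le q<4+\sqrt{8/n}$,
\[
\int_{M\cap B_1}\reg^{-q}\le C(n,q)\,\Hn(M).
\]
\end{corollary}

Thus, however large the area is, the part of $M\cap B_1$ that is not covered by smooth graphs of radius comparable to $s$ has area at most $Cs^4\Hn(M)$. For area-minimizing hypersurfaces, Cheeger and Naber \cite{CN13} bound this integral for all $q<7$, with a constant that depends on a mass bound. We do not reach that range of exponents.

The proof also applies in curved ambient spaces. For a closed two-sided minimal hypersurface $M$ of a Riemannian manifold $N$, let $\lambda_1(M)\le\lambda_2(M)\le\dots$ be the eigenvalues of $-\Delta-|A|^2-\operatorname{Ric}_N(\nu,\nu)$. Ambrozio, Carlotto and Sharp \cite{ACS16} proved that, for $n\le6$, embedded hypersurfaces with bounded volume and $\lambda_p\ge-\mu$ subconverge smoothly away from at most $p-1$ points. The following regularity statement holds for immersions of any volume, with no upper bound on $n$.

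\begin{corollary}\label{cor:closed}
Let $N^{n+1}$ be a closed Riemannian manifold and let $M$ be a closed two-sided minimal hypersurface immersed in $N$, with $\lambda_p(M)\ge-\mu$ for some $p\ge1$ and $\mu\ge0$. Then, for all $s>0$,
\[
\Hn\big(\{\reg<s\}\big)\le C(N)\,(p^{2/n}+\mu)\,s^2\,\Hn(M).
\]
In particular, this holds with $\mu=0$ and $p=\operatorname{index}(M)+1$.
\end{corollary}

Our substitute for an area bound is the Green function $G$ of $M$, which has also been a main tool in the stable Bernstein problem \cite{CL24}. It lies below its Euclidean counterpart, and its integral over any ambient ball obeys the sharp Euclidean bound, whatever the number of sheets. Let $g\le1$ be the ratio of the two Green functions. We show that, for a typical pole, $g$ is close to either $0$ or $1$ in an integral sense. Stability then forces $g$ to omit a value near $1$. Hence the component containing the pole has area ratio close to one, and Allard's theorem applies to it.

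\section{Preliminaries}

We call a submanifold $N^{n+1}\subset\R^\ell$ \textsl{normalized} if its second fundamental form $\mathrm{II}$ satisfies $|\mathrm{II}|,|\nabla\mathrm{II}|\le1$ and, for all $z,z'\in N$, the component of $z'-z$ normal to $N$ at $z'$ has length at most $|z'-z|^2$. The space $\R^{n+1}$ is normalized. So is every sufficiently large dilate of a closed manifold isometrically embedded in $\R^\ell$.

Let $N$ be normalized and let $F:M^n\to N$ be a two-sided minimal immersion. Its mean curvature in $\R^\ell$ is at most $n$. Constants denoted by $C$, or implicit in $\lesssim$ and $O(\cdot)$, depend only on $n$ and $\ell$. We write $\omega_n$ for the volume of the unit $n$-ball.

Given a \textsl{centre} $z\in N$, set
\[
r=|F-z|,\qquad X=\tfrac12\nabla r^2,\qquad h=\langle F-z,\nu\rangle .
\]
Then $F-z=X+h\nu+\xi$, where $\xi$ is normal to $N$ and $|\xi|\le r^2$. Differentiating gives $\nabla X=\mathrm{Id}+hA+\langle\xi,\mathrm{II}\rangle$ and $\nabla h=-AX+\langle\xi,\mathrm{II}(\cdot,\nu)\rangle$. Hence
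\begin{equation}\label{eq:X}
0\le r^2-|X|^2\le h^2+r^4,\qquad \nabla X=\mathrm{Id}+hA+O(r^2),\qquad \dv X=n+O(r^2).
\end{equation}
The Codazzi equation gives $\dv A=O(1)$, so that on $\{r\le5\}$
\begin{equation}\label{eq:h}
|\nabla h|\lesssim r(1+|A|),\qquad \big|\Delta h+|A|^2h\big|\lesssim r+r^2|A| .
\end{equation}

We shall use three classical facts, none of which requires an a priori area bound (see \cite{MS73,All72,Sim83}).

\smallskip
(a) \textsl{The Sobolev inequality.} For compactly supported $v$,
\[
\|v\|_{L^{2n/(n-2)}}^2\lesssim\int|\nabla v|^2+v^2 .
\]
By Moser iteration, if $\rho\le1$, the ball $\B_\rho(y)$ is relatively compact and $v\ge0$ satisfies $\Delta v\ge-K\rho^{-2}v$ weakly there, then $v(y)\le C(K)\rho^{-n}\int_{\B_\rho(y)}v$. In particular $\Hn(\B_\rho(y))\gtrsim\rho^n$.

\smallskip
(b) \textsl{The monotonicity formula.} Let $\sigma\le1$ and let $w\ge0$ be Lipschitz on $\{r<\sigma\}$, with support relatively compact in $M$. For a suitable $C_0=C_0(n,\ell)$ put
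\[
\Theta_w(\rho)=\frac{e^{C_0\rho^2}}{\omega_n\rho^n}\int_{\{r<\rho\}}w .
\]
Then $\Theta_w(0^+)\ge w(y)$ whenever $F(y)=z$, and
\begin{equation}\label{eq:mono}
\Theta_w'(\rho)\ge\frac{e^{C_0\rho^2}}{2\omega_n\rho^{n+1}}\int_{\{r<\rho\}}(\rho^2-r^2)\,\Delta w
\end{equation}
on $(0,\sigma)$, all derivatives being distributional. This follows by integrating $\dv(wX)$ over $\{r<\rho\}$.

\smallskip
(c) \textsl{Allard's theorem, with Schauder estimates.} There is $\tau=\tau(n,\ell)>0$ with the following property. Let $\rho\le\tau$ and let $W\subset M$ be an open set, properly immersed in $B_\rho(z)$, with $z\in F(W)$ and $\Hn(W)\le(1+\tau)\omega_n\rho^n$. Then $|A|\lesssim1/\rho$ on $W\cap\{r<\tau\rho\}$.

\smallskip
Stability will be used in the weakened form
\begin{equation}\label{eq:stab}
\int|A|^2v^2\le\int|\nabla v|^2+v^2 ,
\end{equation}
and only through the next lemma. It is a local version of the Bochner argument in \cite{SY76,CSZ97}.

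\begin{lemma}\label{lem:boch}
Suppose that \eqref{eq:stab} holds for functions compactly supported in an open set $U$, and that $\Delta f=mf$ in $U$ for a constant $m\ge0$. Then, for every Lipschitz $\chi$ with compact support in $U$,
\[
\int|A|^2\chi^2|\nabla f|^2+\|\chi\nabla f\|^2_{L^{2n/(n-2)}}\lesssim\int(|\nabla\chi|^2+\chi^2)|\nabla f|^2 .
\]
\end{lemma}

\begin{proof}
Let $u=|\nabla f|$ and $\theta=(n-1)/n$. Since $A$ is trace-free, the Gauss equation gives $\operatorname{Ric}_M\ge-\theta|A|^2-C$. By the Bochner formula, $\frac12\Delta u^2\ge|\nabla u|^2-(\theta|A|^2+C)u^2$. Therefore
\[
\int|\nabla(\chi u)|^2=\int u^2|\nabla\chi|^2+\chi^2\big(|\nabla u|^2-\tfrac12\Delta u^2\big)
\le\int u^2|\nabla\chi|^2+(\theta|A|^2+C)\chi^2u^2 .
\]
Apply \eqref{eq:stab} to $v=\chi u$. As $\theta<1$, we obtain $\int|\nabla(\chi u)|^2\lesssim\int(|\nabla\chi|^2+\chi^2)u^2$. The lemma now follows from \eqref{eq:stab} and (a).
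\end{proof}

For a smooth, relatively compact domain $\Omega\subset M$, let $G_x$ be the Dirichlet Green function of $m-\Delta$ with pole $x$. We extend it by zero and normalize it by $(m-\Delta)G_x=n(n-2)\omega_n\delta_x$. The constant $m$ is fixed once and for all in the following comparison lemma, which is in the spirit of \cite{CLY84}.

\begin{lemma}\label{lem:green}
If $m=m(n,\ell)\ge1$ is large enough, then for all $\rho>0$, $y\in M$ and $z\in N$ with $|z-F(x)|\ge\rho$,
\begin{gather}
\int_{\{|F-F(x)|<\rho\}}G_x\le\tfrac n2\,\omega_n\rho^2,\qquad
\int_{\{|F-z|<\rho\}}G_x\le\omega_n\rho^n|z-F(x)|^{2-n},\label{eq:mass}\\
G_x(y)\le|F(y)-F(x)|^{2-n}.\label{eq:point}
\end{gather}
\end{lemma}

\begin{proof}
Let $u(r)=r^{2-n}$ for $r\ge\rho$, and $u(r)=\frac n2\rho^{2-n}-\frac{n-2}2\rho^{-n}r^2$ for $r\le\rho$. This function is $C^{1,1}$, and $u'/r=-(n-2)\max(r,\rho)^{-n}$. For an arbitrary centre $z$ we have $\Delta u=(u'/r)\dv X+(u'/r)'|X|^2/r$. By \eqref{eq:X}, if $m$ is large,
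\[
(m-\Delta)u\ge n(n-2)\rho^{-n}\mathbf 1_{\{r<\rho\}} .
\]
Since $u>0$, Green's formula gives $\int_{\{r<\rho\}}G_x\le\omega_n\rho^nu(|F(x)-z|)$. This contains both inequalities in \eqref{eq:mass}. Taking $z=F(y)$ and letting $\rho\to0$ gives \eqref{eq:point}.
\end{proof}

\section{Proofs}

We first prove a regularity criterion at a single point, and then obtain Theorem \ref{thm:main} by averaging.

Let $N$ be normalized. Let $x\in M$ be such that $\B_5(x)$ is relatively compact and \eqref{eq:stab} holds for functions supported in $\B_5(x)$. Fix a smooth domain $\Omega$ with $\overline{\B_3(x)}\subset\Omega\subset\B_4(x)$. Write $G=G_x$, and take $F(x)$ as the centre.

\begin{proposition}\label{prop:point}
There is $c=c(n,\ell)>0$ such that $\reg(x)\ge c$, provided that
\begin{equation}\label{eq:hyp}
\int_\Omega\frac{G\,|A|^2}{r}\le1 .
\end{equation}
\end{proposition}

We assume \eqref{eq:hyp} until this proposition is proved, and set
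\[
g:=r^{n-2}G .
\]
By \eqref{eq:point}, $0\le g\le1$. The function $g$ is continuous and $g(x)=1$. It vanishes on $\partial\Omega$ and at the finitely many other points of $\Omega$ where $r=0$.

\begin{lemma}\label{lem:bimodal}
For all $\rho>0$ we have $\int_{\{r<\rho\}}g(1-g)\lesssim\rho^{n+1/4}$. Moreover, $g\lesssim r^{1/4}$ outside $\B_2(x)$.
\end{lemma}

\begin{proof}
\textsl{Step 1: estimates on annuli.} For $\rho\le4$ let $R_\rho=\Omega\cap\{\rho\le r\le2\rho\}$. Since $\Delta G\ge0$ away from $x$ and $G=0$ on $\partial\Omega$,
\begin{equation}\label{eq:cacc}
\int v^2|\nabla G|^2\le4\int G^2|\nabla v|^2
\end{equation}
for every Lipschitz $v$ that vanishes near $x$. Let $\chi_\rho$ be a cutoff function of $r$, equal to $1$ on $[\rho,2\rho]$ and supported in $[\rho/2,4\rho]$. Let $\chi_0$ be a $1$-Lipschitz function, equal to $1$ on $\B_2(x)$ and to $0$ outside $\B_3(x)$. We use Lemma \ref{lem:green}, then \eqref{eq:cacc} with $v=\chi_\rho$, then Lemma \ref{lem:boch} with $\chi=\chi_0\chi_\rho$. This gives
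\begin{equation}\label{eq:ann}
\int_{R_\rho}G\lesssim\rho^2,\qquad
\int_{R_\rho}|\nabla G|^2+\frac{G^2}{r^2}\lesssim\rho^{2-n},\qquad
\int_{R_\rho\cap\B_2(x)}|A|^2|\nabla G|^2\lesssim\rho^{-n}.
\end{equation}
In particular $\int G/r\lesssim1$.

Next consider $w=h^2r^{-3}$. From \eqref{eq:X} and \eqref{eq:h},
\[
\Delta h^2\le Cr^2(1+|A|^2),\qquad \Delta r^{-3}\le-3(n-5)r^{-5}+Cr^{-3},
\]
and $|\nabla h^2|\,|\nabla r^{-3}|\lesssim|h|(1+|A|)r^{-3}$. Since $n\ge6$, Young's inequality yields
\[
(m-\Delta)w\ge2h^2r^{-5}-C(1+|A|^2)r^{-1}.
\]
The function $h$ vanishes to second order at each zero of $r$. So near these points $w$, $\nabla w$ and $\Delta w$ are of order $r$, $1$ and $r^{-1}$ respectively, and Green's formula applies. As $w\ge0=w(x)$, it gives $\int G\,(m-\Delta)w\le0$. By \eqref{eq:hyp} we conclude that $\int Gh^2r^{-5}\lesssim1$.

Using also \eqref{eq:point}, and \eqref{eq:cacc} with $v=h\chi_\rho$, we find
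\begin{equation}\label{eq:tilt}
\int_{R_\rho}h^2\Big(|\nabla G|^2+\frac{G^2}{r^2}\Big)
\lesssim\rho^{2-n}\int_{\{\rho/2\le r\le4\rho\}}G\Big(r^2(1+|A|^2)+\frac{h^2}{r^2}\Big)\lesssim\rho^{5-n}.
\end{equation}

\smallskip
\textsl{Step 2: a Rellich identity.} The following computation is of the type that underlies the Almgren and Weiss monotonicity formulae (see \cite{Wei99}). Put
\[
\alpha=\tfrac14,\qquad k=n-2-\alpha,\qquad a=n-2-\tfrac\alpha2,\qquad b=\tfrac k2\big(n-2+\tfrac\alpha2\big).
\]
With $P=\langle X,\nabla G\rangle$, consider the vector field
\[
Y=r^k\Big(P\,\nabla G-\tfrac12|\nabla G|^2X\Big)+a\,r^kG\,\nabla G+b\,r^{k-2}G^2X .
\]
It is locally Lipschitz in $\Omega\setminus\{x\}$. We use \eqref{eq:X}, the equation $\Delta G=mG$ and the relation $n-2+k=2a$. The divergences of the three summands are then, respectively,
\begin{align*}
&-a\,r^k|\nabla G|^2+k\,r^{k-2}P^2+O(\mathcal E),\\
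&a\,r^k|\nabla G|^2+ak\,r^{k-2}GP+O(\mathcal E),\\
&2b\,r^{k-2}GP+2ab\,r^{k-2}G^2+O(\mathcal E),
\end{align*}
where
\[
\mathcal E=r^k|h||A||\nabla G|^2+r^{k-2}(h^2+r^4)\Big(|\nabla G|^2+\frac{G^2}{r^2}\Big).
\]
Now $ak+2b=2k(n-2)$ and $2ab=k\big((n-2)^2-\alpha^2/4\big)$. Hence
\begin{equation}\label{eq:div}
\dv Y=k\,r^{k-2}\big(P+(n-2)G\big)^2-\frac{k\alpha^2}4\,r^{-n-\alpha}g^2+O(\mathcal E).
\end{equation}

Let $0\le\varphi\le1$ be a $2$-Lipschitz function, equal to $1$ on $\B_{1/2}(x)$ and to $0$ outside $\B_1(x)$. By \eqref{eq:ann}, \eqref{eq:tilt} and the Cauchy--Schwarz inequality,
\[
\int_{R_\rho}\varphi\,\mathcal E\lesssim\rho^{1/2-\alpha},\qquad \int_{R_\rho}|\nabla\varphi||Y|\lesssim\rho^{1-\alpha}.
\]
Both bounds are summable over dyadic $\rho\le4$.

For small $\epsilon$, let $D_\epsilon$ be the component of $\{r<\epsilon\}$ that contains $x$. Near $x$ we have $G=r^{2-n}+O(r^{3-n})$ and $\nabla G=\nabla r^{2-n}+O(r^{2-n})$. Here, and in the $o(1)$ terms below, the errors may depend on $M$; they disappear as $\epsilon\to0$. The flux of $Y$ out of $D_\epsilon$ is thus
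\[
n\omega_n\Big(\tfrac12(n-2)^2-a(n-2)+b\Big)\epsilon^{-\alpha}+o(1)=n\omega_n\frac{k\alpha}4\,\epsilon^{-\alpha}+o(1).
\]
We integrate $\dv(\varphi Y)$ over $\Omega\setminus D_\epsilon$ and discard the square in \eqref{eq:div}. The set $\{r<\epsilon\}\setminus D_\epsilon$ contributes $o(1)$, so
\begin{equation}\label{eq:lower}
\int_{\{r\ge\epsilon\}}r^{-n-\alpha}\varphi\,g^2\ge\frac{n\omega_n}\alpha\,\epsilon^{-\alpha}-C-o(1).
\end{equation}

\smallskip
\textsl{Step 3: conclusion.} Let $\mathcal M(\rho)=\int_{\{r<\rho\}}G$. Then $\mathcal M(\rho)\le\frac n2\omega_n\rho^2$ by \eqref{eq:mass}, while $\mathcal M(\epsilon)\ge\frac n2\omega_n\epsilon^2-O(\epsilon^3)$. Therefore
\[
\int_{\{r\ge\epsilon\}}r^{-n-\alpha}g=-\frac{\mathcal M(\epsilon)}{\epsilon^{2+\alpha}}+(2+\alpha)\int_\epsilon^\infty\frac{\mathcal M(\rho)}{\rho^{3+\alpha}}\,d\rho\le\frac{n\omega_n}\alpha\,\epsilon^{-\alpha}+o(1).
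\]
Subtracting \eqref{eq:lower} and letting $\epsilon\to0$, we arrive at
\begin{equation}\label{eq:key}
\int r^{-n-\alpha}g\,(1-\varphi g)\lesssim1 .
\end{equation}
Since $1-\varphi g\ge1-g$, the first assertion follows.

For the second, it suffices to consider $y\in\Omega\setminus\B_2(x)$ with $0<\rho:=r(y)\le1$. On $\B_{\rho/2}(y)$ we have $\varphi=0$ and $\rho/2\le r\le2\rho$, and $G$ is subharmonic there. By (a) and \eqref{eq:key},
\[
g(y)\lesssim\rho^{-n}\int_{\B_{\rho/2}(y)}g\lesssim\rho^\alpha .\qedhere
\]
\end{proof}

The integral information in Lemma \ref{lem:bimodal} is compatible with a tiny neck, across which $g$ would drop from $1$ to $0$. The next lemma rules this out. The point is that, by Lemma \ref{lem:boch}, the Dirichlet energy of $G$ cannot concentrate on a set of small area.

\begin{lemma}\label{lem:omit}
There is $t_0=t_0(n,\ell)>0$ with the following property. For each $t\in(0,t_0]$ there are $\rho_0>0$ and $\gamma\in(1-t,1)$, depending only on $n$, $\ell$ and $t$, such that $g\neq\gamma$ on $\{r<\rho_0\}$.
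\end{lemma}

\begin{proof}
Let $t\le1/4$. Let $\kappa$ and $\rho_0$ be small constants, to be chosen, and set $\gamma=(1-t)(1-\kappa)^{2-n}$. For small $\kappa$ this number lies in $(1-t,1)$. Suppose that $g(y)=\gamma$ at a point with $\rho_1:=r(y)<\rho_0$. Then $\rho_1>0$.

Put $\sigma=\kappa\rho_1$ and $U_\rho=\{|F-F(y)|<\rho\}$, and define
\[
f=\big((1-\kappa)\rho_1\big)^{n-2}G\quad\text{on }U_\sigma .
\]
Then $f(y)=1-t$ and $(1-C\kappa)g\le f\le g\le1$. By \eqref{eq:mass} and Lemma \ref{lem:bimodal},
\begin{equation}\label{eq:f}
\int_{U_\sigma}f\le\omega_n\sigma^n,\qquad
\int_{U_\sigma}f(1-f)\lesssim\eta\,\sigma^n,\quad\text{where }\eta:=\kappa+\kappa^{-n}\rho_0^{1/4}.
\end{equation}
We take $\rho_0$ so small that $e^{C_0\sigma^2}\le1+t$ and that, by Lemma \ref{lem:bimodal}, the set
\[
T:=\{\tfrac14\le f\le\tfrac34\}
\]
is contained in $\B_2(x)$.

We now apply \eqref{eq:mono} with centre $F(y)$. Both $f$ and $f^2$ are subharmonic on $U_\sigma$, and $\Delta f^2\ge2|\nabla f|^2$. Hence, for $0<\rho\le\sigma$,
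\[
(1-t)^2\le\Theta_{f^2}(0^+)\le\Theta_{f^2}(\rho)\le\Theta_f(\rho)\le\Theta_f(\sigma)\le1+t .
\]
This has two consequences. First, $\Theta_f(\rho)-\Theta_{f^2}(\rho)\le3t$, so that
\begin{equation}\label{eq:T}
\Hn(T\cap U_\rho)\lesssim t\rho^n\qquad(0<\rho\le\sigma).
\end{equation}
Second, $\Theta_{f^2}$ increases by at most $3t$ on $(0,\sigma)$, so that
\begin{equation}\label{eq:E}
\int_0^\sigma\rho^{1-n}\int_{U_{\rho/2}}|\nabla f|^2\,d\rho\lesssim t .
\end{equation}

For $\rho\le\sigma/4$, let $\chi$ be the product of $\chi_0$ and a radial cutoff that equals $1$ on $U_\rho$ and vanishes outside $U_{2\rho}$. H\"older's inequality, \eqref{eq:T} and Lemma \ref{lem:boch} give
\begin{equation}\label{eq:rev}
\int_{T\cap U_\rho}|\nabla f|^2\le\Hn(T\cap U_\rho)^{2/n}\,\|\chi\nabla f\|^2_{L^{2n/(n-2)}}\lesssim t^{2/n}\int_{U_{2\rho}}|\nabla f|^2 .
\end{equation}

Finally, fix a smooth function $\Phi\ge0$ on $[0,1]$ with $\Phi=0$ on $[0,\frac14]$ and $\Phi(s)=1-s$ on $[\frac34,1]$. The function $w=\Phi(f)$ satisfies
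\[
w(y)=t,\qquad w\lesssim f(1-f),\qquad \Delta w\ge-C|\nabla f|^2\mathbf 1_T-Cf .
\]
Integrating \eqref{eq:mono} over $(0,\sigma/4)$, and using \eqref{eq:f}, \eqref{eq:rev} and \eqref{eq:E}, we obtain
\[
t\le\Theta_w(\sigma/4)+C\int_0^{\sigma/4}\rho^{1-n}\int_{T\cap U_\rho}|\nabla f|^2\,d\rho+C\sigma^2
\le C\big(\eta+t^{1+2/n}+\rho_0^2\big).
\]
The constant $C$ does not depend on $t$, $\kappa$ or $\rho_0$. Choose $t_0$ so that $Ct_0^{2/n}\le1/2$. Given $t\le t_0$, choose first $\kappa$ and then $\rho_0$ so that $C(\eta+\rho_0^2)<t/2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:point}]
Take $t$, $\rho_0$ and $\gamma$ as in Lemma \ref{lem:omit}; we may decrease $\rho_0$ at will. Let $W$ be the component of $\Omega\cap\{r<\rho_0\}$ that contains $x$. Since $g$ is continuous and $g(x)=1$, we have $g>\gamma>1-t$ on $W$. In particular $\overline W$ does not meet $\partial\Omega$, so $W$ is properly immersed in $B_{\rho_0}(F(x))$.

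Let $\vartheta(\rho)=\Hn(W\cap\{r<\rho\})/(\omega_n\rho^n)$. By (b), $\vartheta(\rho)\ge e^{-C_0\rho^2}$. By \eqref{eq:mass},
\[
\rho_0^2\,\vartheta(\rho_0)+(n-2)\int_0^{\rho_0}\vartheta(\rho)\rho\,d\rho
=\frac1{\omega_n}\int_Wr^{2-n}\le\frac1{(1-t)\omega_n}\int_WG\le\frac{n\rho_0^2}{2(1-t)} .
\]
It follows that $\vartheta(\rho_0)\le1+C(t+\rho_0^2)$. We fix $t$ and $\rho_0$, depending only on $n$ and $\ell$, so that (c) applies. Then $|A|\lesssim1/\rho_0$ on $W\cap\{r<\tau\rho_0\}$, and this set contains $\B_{\tau\rho_0}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part (1)]
We prove the following statement for any normalized $N$. \textsl{If $\B_5(x)$ is relatively compact and satisfies \eqref{eq:stab} for every $x\in E$, then}
\begin{equation}\label{eq:unit}
\Hn\big(\{x\in E:\reg(x)<c\}\big)\lesssim\int_{E_4\cap\{|A|>c\}}|A|^2 .
\end{equation}
Part (1) follows from the case $N=\R^{n+1}$ by scaling.

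By inner regularity we may assume that $E$ is compact. Then $E_4$ lies in a smooth, relatively compact domain; let $G'$ be its Green function. The kernel
\[
K(x,y)=\frac{G'(x,y)}{|F(x)-F(y)|}\,\mathbf 1_{\{d_M(x,y)<4\}}
\]
is symmetric. Summing the first inequality in \eqref{eq:mass} over dyadic radii gives $\int K(x,y)\,dy\le C_1(n,\ell)$. Decrease $c$ so that $C_1c^2\le1/2$.

Let $x\in E$ satisfy $\reg(x)<c$. Then \eqref{eq:hyp} fails at $x$, by Proposition \ref{prop:point}. The Green function in \eqref{eq:hyp} is at most $G'(x,\cdot)$, by the maximum principle. Consequently
\[
\int_{E_4\cap\{|A|>c\}}K(x,y)\,|A(y)|^2\,dy\ge1-C_1c^2\ge\tfrac12 .
\]
Integrating over all such $x$ and using the symmetry of $K$, we obtain \eqref{eq:unit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part (2)]
We may assume $R=1$ and $c\le1$. Let $s=1/40$, let $y\in\B_{3/4}(x)$, and set $E=\B_{cs/2}(y)$. If $\reg(y)<cs/2$, then $\reg<cs$ on all of $E$, because $\reg$ is $1$-Lipschitz. Then (a) and part (1) give
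\[
(cs)^n\lesssim\Hn(E)\lesssim s^2(s/c)^{q-2}\int_{\B_1(x)}|A|^q\le s^2(s/c)^{q-2}\varepsilon .
\]
This is false for $\varepsilon$ small. Hence $|A|\le80/c$ on $\B_{3/4}(x)$. Simons' identity \cite{Sim68} now gives $\Delta|A|^q\ge-q|A|^{q+2}\ge-C(n,q)|A|^q$ there, and we conclude with the mean value inequality in (a).
\end{proof}

Corollary \ref{cor:bern} is immediate, since part (2) gives $\sup_{\B_{R/2}(x)}|A|^q\le C\varepsilon R^{-q}$ along a sequence $R\to\infty$.

\begin{proof}[Proof of Corollary \ref{cor:Lq}]
Part (1) of Theorem \ref{thm:main} applies to $E=M\cap B_1$ for all $s\le1/10$, and then $E_{4s}\subset M\cap B_{3/2}$. With constants depending also on $q$, Fubini's theorem gives
\begin{align*}
\int_E\reg^{-q}&\lesssim\Hn(E)+\int_0^{1/10}s^{1-q}\int_{M\cap B_{3/2}\cap\{|A|>c/s\}}|A|^2\,ds\\
&\lesssim\Hn(E)+\int_{M\cap B_{3/2}}|A|^q .
\end{align*}
The last integral is at most $C\Hn(M)$, by Theorem \ref{thm:ssy}.
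\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Embed $N$ isometrically in some $\R^\ell$. In this proof constants depend on $N$. Let $t_1=c_1(1+\mu)^{-1/2}$, where $c_1=c_1(N)$ is so small that $L^{-1}N$ is normalized and $(\mu+\sup|\operatorname{Ric}_N|)L^2\le1$ for all $L\le t_1$.

For $z\in N$, let $\varrho(z)$ be the supremum of the radii $t\le t_1$ for which the first Dirichlet eigenvalue of the Jacobi operator on $F^{-1}(B_t(z))$ is at least $-\mu$ (or this set is empty). The function $\varrho$ is positive and $1$-Lipschitz. As in \cite[Lemma 3.1]{ACS16}, there cannot be $p$ disjoint balls on each of which that eigenvalue is less than $-\mu$. Indeed, test functions supported in them would give $\lambda_p(M)<-\mu$.

So, for $t\le t_1$, the set $\{\varrho<t\}$ is covered by $p-1$ balls of radius $2t$. By monotonicity each of them contains area at most $Ct^n\Hn(M)$. Regarding $\varrho$ as a function on $M$, we deduce that
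\begin{equation}\label{eq:varrho}
\int_M\varrho^{-2}\lesssim\Big(t_1^{-2}+\int_0^{t_1}\min(1,pt^n)\,\frac{dt}{t^3}\Big)\Hn(M)\lesssim(p^{2/n}+\mu)\,\Hn(M).
\end{equation}

Since $\varrho$ is $1$-Lipschitz, we can cover $N$ by balls $B_{\varrho(z_i)/4}(z_i)$ whose doubles have bounded overlap. On each doubled ball $\varrho$ is comparable to $\varrho(z_i)$. Testing the eigenvalue bound there with a cutoff function, and summing over $i$, gives $\int_M|A|^2\lesssim\int_M\varrho^{-2}$.

Now let $L=s/c$ and $E=\{\varrho>5L\}\subset M$. If $E$ is not empty, then $L\le t_1$. After dilating by $L^{-1}$, the hypotheses of \eqref{eq:unit} hold on $E$. Scaling back, we get in all cases
\[
\Hn(\{\reg<s\})\le\Hn(\{\varrho\le5L\})+CL^2\int_M|A|^2\lesssim s^2\int_M\varrho^{-2}.
\]
Together with \eqref{eq:varrho}, this completes the proof.
\end{proof}

\begin{remark}\label{rem:sharp}
For $n\ge7$ there are complete, non-flat, area-minimizing hypersurfaces, namely the smooth leaves asymptotic to the Simons cone \cite{BDG69} and their products with Euclidean factors. Their area growth is Euclidean, so stability gives $\int_{\B_R}|A|^2\le CR^{n-2}$. Hence, for $q=2$, neither the exponent nor the smallness assumption in Corollary \ref{cor:bern} can be relaxed.
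\end{remark}

\begin{remark}
Stability cannot be dropped from Theorem \ref{thm:main}. A catenoid with neck of size $\epsilon$ has $\int|A|^2=C\epsilon^{n-2}$, while its curvature at the neck is of order $1/\epsilon$. On the other hand, stability entered the proof of that theorem only through Lemma \ref{lem:boch}. It therefore remains true if one merely assumes $\delta\int|A|^2v^2\le\int|\nabla v|^2$ for some $\delta>(n-1)/n$, with constants depending also on $\delta$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{All72} W.~K.~Allard, \textit{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem{ACS16} L.~Ambrozio, A.~Carlotto and B.~Sharp, \textit{Compactness of the space of minimal hypersurfaces with bounded volume and $p$-th Jacobi eigenvalue}, J. Geom. Anal. \textbf{26} (2016), 2591--2601.

\bibitem{Bel25} C.~Bellettini, \textit{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. \textbf{240} (2025), 1--34.

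\bibitem{BDG69} E.~Bombieri, E.~De Giorgi and E.~Giusti, \textit{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969), 243--268.

\bibitem{CSZ97} H.-D.~Cao, Y.~Shen and S.~Zhu, \textit{The structure of stable minimal hypersurfaces in $\R^{n+1}$}, Math. Res. Lett. \textbf{4} (1997), 637--644.

\bibitem{CN13} J.~Cheeger and A.~Naber, \textit{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. \textbf{66} (2013), 965--990.

\bibitem{CLY84} S.~Y.~Cheng, P.~Li and S.~T.~Yau, \textit{Heat equations on minimal submanifolds and their applications}, Amer. J. Math. \textbf{106} (1984), 1033--1065.

\bibitem{CL24} O.~Chodosh and C.~Li, \textit{Stable minimal hypersurfaces in $\R^4$}, Acta Math. \textbf{233} (2024), 1--31.

\bibitem{CLMS24} O.~Chodosh, C.~Li, P.~Minter and D.~Stryker, \textit{Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

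\bibitem{CM26} T.~H.~Colding and W.~P.~Minicozzi II, \textit{Minimal submanifolds confined in space}, arXiv:2605.15031.

\bibitem{dCP82} M.~do Carmo and C.~K.~Peng, \textit{Stable complete minimal hypersurfaces}, Proceedings of the 1980 Beijing Symposium on Differential Geometry and Differential Equations, Science Press, 1982, 1349--1358.

\bibitem{HLW26} H.~Hong, H.~Li and G.~Wang, \textit{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

\bibitem{Maz24} L.~Mazet, \textit{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

\bibitem{MS73} J.~H.~Michael and L.~Simon, \textit{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem{MX26} P.~Minter and Z.~Xiao, \textit{An optimal regularity theory for immersed stable minimal hypersurfaces with small singular set}, arXiv:2605.05041.

\bibitem{Sch83} R.~Schoen, \textit{Estimates for stable minimal surfaces in three-dimensional manifolds}, Ann. of Math. Stud. \textbf{103} (1983), 111--126.

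\bibitem{SS81} R.~Schoen and L.~Simon, \textit{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

\bibitem{SSY75} R.~Schoen, L.~Simon and S.~T.~Yau, \textit{Curvature estimates for minimal hypersurfaces}, Acta Math. \textbf{134} (1975), 275--288.

\bibitem{SY76} R.~Schoen and S.~T.~Yau, \textit{Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature}, Comment. Math. Helv. \textbf{51} (1976), 333--341.

\bibitem{SZ98} Y.-B.~Shen and X.-H.~Zhu, \textit{On stable complete minimal hypersurfaces in $\R^{n+1}$}, Amer. J. Math. \textbf{120} (1998), 103--116.

\bibitem{Sim83} L.~Simon, \textit{Lectures on geometric measure theory}, Proc. Centre Math. Anal. ANU \textbf{3} (1983).

\bibitem{Sim68} J.~Simons, \textit{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968), 62--105.

\bibitem{Wei99} G.~S.~Weiss, \textit{A homogeneity improvement approach to the obstacle problem}, Invent. Math. \textbf{138} (1999), 23--50.

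\end{thebibliography}
\end{document}
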